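\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand\pr{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\Sym{\mathbb S}
\newcommand\ZZ{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\eps{\varepsilon}
\newcommand\Po{\mathrm{Po}}
\newcommand\sgn{\operatorname{sgn}}

\begin{document}

\title{Hamilton cycles in random 2-regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Random $d$-regular digraphs and unions of $d$ random permutations are Hamiltonian with probability
tending to one if $d\geq3$, and with probability tending to zero if $d=2$
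[Cooper, Frieze and Molloy 1994; Frieze 2001; Cooper 2001].
We find the asymptotic probability for $d=2$ in both models.
The union of two random permutations of $n$ points has a directed Hamilton cycle with probability
$(f(\log_2n)+o(1))n^{-\delta}(\ln n)^{-3/2}$.
Here $\delta=0.086\ldots$ is the exponent from Erd\H{o}s's multiplication table problem,
and $f$ is a positive continuous function of period one.
For a uniformly random $2$-regular digraph the probability is asymptotic to a constant times $n^{-1/2}$.
The main tool is a formula for the probability that several translates of one random permutation are all $n$-cycles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
A digraph is \emph{$d$-regular} if all its in-degrees and out-degrees equal $d$.
There are two standard ways to generate such a digraph on $[n]=\{1,\ldots,n\}$.
One is to choose $\vec G(n,d)$ uniformly among those without loops or repeated arcs.
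The other is to take $d$ independent uniformly random permutations and to join each vertex to its $d$ images.

Robinson and Wormald~\cite{RW} proved that random regular graphs of degree at least three are Hamiltonian
with high probability (w.h.p.).
Cooper, Frieze and Molloy~\cite{CFM} obtained the directed analogue for $\vec G(n,d)$, $d\geq3$,
and Frieze~\cite{Frieze} obtained it for three random permutations.
Both results fail for $d=2$.
In $\vec G(n,2)$ the expected number of Hamilton cycles tends to zero.
For two random permutations this expectation stays bounded away from zero,
but Cooper~\cite{Cooper} showed that w.h.p.\ there is nevertheless no Hamilton cycle.

These results leave open how rare Hamilton cycles are for $d=2$.
In the uniform model this amounts to counting the Hamiltonian $2$-regular digraphs.
To our knowledge, not even the polynomial order of the probability had been determined in either model.
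In this paper we give asymptotic formulas for both.

\subsection{Alternating cycles}\label{sec:alt}
For $\sigma,\tau$ in the symmetric group $\Sym_n$, let $\cD(\sigma,\tau)$ be the digraph with arcs
$(v,\sigma(v))$ and $(v,\tau(v))$, $v\in[n]$.
Write $\tau=\sigma\rho$.
If $\sigma,\tau$ are independent and uniform, then so are $\sigma,\rho$.
We call the cycles of $\rho$ \emph{blocks}.
They correspond to the cycles of $\cD(\sigma,\tau)$ whose arcs alternate in direction.

Suppose that there are $c$ blocks, of lengths $\ell_1,\ldots,\ell_c$.
For a \emph{word} $x\in\{0,1\}^c$ let $\rho_x$ be the product of the blocks $j$ with $x_j=1$.
A permutation that maps each $v$ to $v$ or to $\rho(v)$ acts on each block either trivially or as $\rho$.
Hence, the cycle factors of $\cD(\sigma,\sigma\rho)$ are exactly the permutations $\sigma\rho_x$.
For fixed $\rho$ and uniform $\sigma$ we therefore define
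\[
H(\ell_1,\ldots,\ell_c)=\pr[\cD(\sigma,\sigma\rho)\text{ is Hamiltonian}]
=\pr[\sigma\rho_x\text{ is an $n$-cycle for some }x].
\]
This probability depends only on the block lengths.

Each $\sigma\rho_x$ is an $n$-cycle with probability $1/n$, so $H\leq\min\{1,2^c/n\}$.
Averaging this bound over a uniform $\rho$ gives $O(n^{-\delta}(\ln n)^{-1/2})$, where
\[
\delta=1-\frac{1+\ln\ln2}{\ln2}=0.086\ldots.
\]
But the $2^c$ events are correlated in two ways.
Switching a short block often turns one Hamilton cycle into another.
Moreover, a short directed cycle rules out a positive fraction of all words at once.
We will quantify both effects exactly.

\subsection{Results}
Define the positive continuous $1$-periodic function
\begin{equation}\label{eq:g}
g(t)=\sum_{j\in\ZZ}(\ln2)^{j-t}\bigl(1-\exp(-2^{j-t})\bigr).
\end{equation}

\begin{theorem}\label{thm:perm}
There is a finite non-zero Borel measure $\mu$ on $\mathbb R/\ZZ$ such that the following holds with
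$f(t)=\int g(t-s)\,d\mu(s)$.
If $\sigma,\tau\in\Sym_n$ are independent and uniformly random, then
\[
\pr[\cD(\sigma,\tau)\text{ is Hamiltonian}]=\bigl(f(\log_2n)+o(1)\bigr)\,n^{-\delta}(\ln n)^{-3/2}.
\]
\end{theorem}

Green and Sawhney~\cite{GS} showed that $\max g/\min g<1+2\cdot10^{-7}$, and $f$ inherits this bound.

To state the result for the uniform model, let
\[
w(\ell_1,\ldots,\ell_j)=2^{-j}(\ell_1+\cdots+\ell_j)\,H(\ell_1,\ldots,\ell_j)
\]
be the ratio of $H$ to its first moment bound.
We will see that $w$ cannot increase when an entry is appended.
Thus, $w$ extends to infinite lists by taking the limit.
Let $\ell^*$ be the random non-decreasing list that contains $\Po(1/k)$ copies of $k$,
independently for each $k\geq2$.

\begin{theorem}\label{thm:unif}
The constant $\kappa=\E[w(\ell^*)]$ lies in $(0,1)$, and
\[
\pr[\vec G(n,2)\text{ is Hamiltonian}]\sim\kappa\sqrt{e\pi/n}.
\]
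\end{theorem}

The proofs rest on a result that may be of use elsewhere.
Let $a=(a_1,\ldots,a_r)\in\Sym_n^r$.
For $A\subset[r]$ let $(n+1)q_A$ be the number of points at which all $a_k$, $k\in A$, coincide, and set
\begin{equation}\label{eq:F}
F(a)=\prod_{A\subset[r],\,|A|\geq2}(1-q_A)^{(-1)^{|A|-1}}.
\end{equation}
Call $a$ \emph{$\eps$-separated} if any two of $a_1,\ldots,a_r$ differ in at least $\eps n$ points.

\begin{theorem}\label{thm:joint}
Fix $r\geq1$ and $\eps>0$.
If $a\in\Sym_n^r$ is $\eps$-separated and all $a_k$ have the same sign, then for a uniformly random $\sigma\in\Sym_n$,
\[
\pr[\sigma a_1,\ldots,\sigma a_r\text{ are all $n$-cycles}]\sim2^{r-1}F(a)\,n^{-r},
\]
uniformly in $a$.
\end{theorem}

\subsection{Discussion and further related work}
The expression $n^{-\delta}(\ln n)^{-3/2}$ is familiar from the anatomy of integers and permutations.
Ford~\cite{Ford} found the order of magnitude in the multiplication table problem.
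For the probability that a random permutation fixes a set of size $k$,
Pemantle, Peres and Rivin~\cite{PPR} obtained the exponent $\delta$,
and Eberhard, Ford and Green~\cite{EFG} obtained the order $k^{-\delta}(\ln k)^{-3/2}$.
Recently Green and Sawhney~\cite{GS} gave an asymptotic formula, which features the function~\eqref{eq:g}.

Our average over the block lengths follows the strategy of these papers.
The change of measure and the barrier condition go back to~\cite{Ford,EFG},
and the treatment of the two ends of a conditioned random walk is modelled on~\cite{GS}.
There the $2^c$ choices are subset sums.
Here they are permutations, and the new work lies in finding the joint law of the events that they are $n$-cycles.
As in~\cite{GS}, we obtain $\mu$ as a limit rather than in closed form, and we do not know whether $f$ is constant.

For $r=2$, Theorem~\ref{thm:joint} concerns the factorisations of a permutation into two $n$-cycles.
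These were counted exactly by Boccara~\cite{Boccara} and Stanley~\cite{Stanley}.
Our proof for general $r$ uses no character theory.
The factor $F$ reflects the influence of short directed cycles, as in the small subgraph conditioning
method of Robinson and Wormald~\cite{RW} and Janson~\cite{Janson}.
In that method the expected number of solutions is large and two moments suffice.
In the regime that governs Theorem~\ref{thm:perm} the expectation is bounded,
the limit is a mixed Poisson law, and we need all moments.

\subsection{Preliminaries and notation}
We compose permutations from right to left.
We write $h_n=\sum_{k\leq n}1/k$, $\gamma$ for Euler's constant and $(Z)_r=Z(Z-1)\cdots(Z-r+1)$.
Further, $\E[X;\cE]$ is the expectation of $X$ times the indicator of $\cE$.
Throughout, $\theta=1/\ln2$, so that $\delta=1-\theta+\log_2\theta$.

Let $\phi\in\Sym_n$ and $U\subset[n]$.
The \emph{return map} $\phi_U$ is the permutation of $U$ obtained by deleting all other points from the cycles of $\phi$.
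We say that $U$ \emph{covers} $\phi$ if it meets every cycle of $\phi$.

\begin{fact}\label{fact:return}
Let $|U|=m\geq1$.
Each permutation of $U$ is the return map of exactly $(n-1)!/(m-1)!$ permutations covered by $U$.
If $\beta$ fixes all points outside $U$, then $(\phi\beta)_U=\phi_U\beta_U$,
and $U$ covers $\phi\beta$ if and only if it covers $\phi$.
\end{fact}
\begin{proof}
For the first claim, insert the points outside $U$ one at a time, each directly after a point that is already present.
The second holds because $\phi\beta$ and $\phi$ agree outside $U$.
\end{proof}

Definition~\eqref{eq:F} extends to functions $a_1,\ldots,a_r$ on any measure space $(\Omega,\nu)$ of mass at most one.
We let $q_A$ be the measure of the set where the $a_k$, $k\in A$, coincide,
and assume that $q_{jk}=q_{\{j,k\}}<1$ for $j\neq k$.
For permutations of $[n]$, each point has mass $1/(n+1)$.

\begin{fact}\label{fact:F}
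We have $1\leq F\leq\prod_{j<k}(1-q_{jk})^{-1}$ and
$F\leq\prod_{k=2}^r\bigl(15k\sum_{j<k}(1-q_{jk})^{-1}\bigr)$.
\end{fact}
\begin{proof}
Expand the logarithm and group the sets $A$ by their largest element $k$.
By inclusion--exclusion,
\begin{equation}\label{eq:series}
\ln F=\sum_{t\geq1}\frac1t\sum_{|A|\geq2}(-1)^{|A|}q_A^t
=\sum_{t\geq1}\frac1t\sum_{k=2}^r\nu^{\otimes t}\Bigl(\bigcup_{j<k}\{a_j=a_k\}^t\Bigr).
\end{equation}
This yields $F\geq1$, and the union bound yields the first upper bound.
For the second, let $q=\max_{j<k}q_{jk}$ and $L=\lceil k/(1-q)\rceil$.
The contribution of $k$ to~\eqref{eq:series} is at most
$\sum_t\min\{1,kq^t\}/t\leq2+\ln L\leq\ln(15k/(1-q))$.
\end{proof}

Finally, we need the following known estimates for random walks that stay non-negative.

\begin{theorem}[\cite{Kozlov,VW,Doney,DW}]\label{thm:walk}
Let $(R_i)$ be a random walk with $R_0=0$ and step distribution $1-\Po(1)$ or $\Po(1)-1$.
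For integers $x,y\geq0$ let $Q_k(x,y)=\pr[x+R_i\geq0\text{ for all }i\leq k,\ x+R_k=y]$.
\begin{enumerate}
\item Uniformly in $k,x,y$, we have $\sum_zQ_k(x,z)=O((x+1)(k+1)^{-1/2})$ and
\[
Q_k(x,y)=O\bigl((x+1)(y+1)(k+1)^{-3/2}\bigr).
\]
\item There is a function $V(x)=\Theta(x+1)$ with $\sum_yQ_1(x,y)V(y)=V(x)$ such that for each fixed $x$,
\[
kQ_k(x,y)=V(x)\varphi(y/\sqrt k)+o(1)\quad\text{uniformly in $y$, where }\varphi(u)=ue^{-u^2/2}.
\]
\end{enumerate}
\end{theorem}

The second bound in (1) follows from the first.
Indeed, cut the walk into three equal pieces, reverse the last one, and apply the local limit theorem to the middle one.

\section{Outline of the proof}

We first study the joint cycle structure of $\sigma a_1,\ldots,\sigma a_r$.
From this we derive the limit of $H$ for given block lengths, and finally we average over the lengths.

\subsection{Simultaneous cycles}
We need a version of Theorem~\ref{thm:joint} with marked points.
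Let $a\in\Sym_n^r$, $1\leq K\leq n$ and $s\in\Sym_K^r$.
Choose $\sigma\in\Sym_n$ and a tuple $(o_1,\ldots,o_K)$ of distinct points independently and uniformly.
Let $P_a(s)$ be the probability that, for every $k$, the set $\{o_1,\ldots,o_K\}$ covers $\sigma a_k$
and the return map of $\sigma a_k$ sends each $o_j$ to $o_{s_k(j)}$.
Call $s$ \emph{admissible} if $\sgn(a_k)\sgn(s_k)$ does not depend on $k$.
In Section~\ref{sec:joint} we prove the following.

\begin{proposition}\label{prop:joint}
Fix $r\geq1$.
\begin{enumerate}
\item Uniformly in $K\leq n$ and $a\in\Sym_n^r$, we have $\sum_sP_a(s)=O(K^rn^{-r}F(a))$.
\item If $s$ is not admissible, then $P_a(s)=0$.
For fixed $K$ and $\eps>0$, uniformly in $\eps$-separated $a$ and admissible $s$,
\[
P_a(s)=\frac{2^{r-1}F(a)+o(1)}{((K-1)!)^r\,n^r}.
\]
\end{enumerate}
\end{proposition}

Since $F\geq1$, the case $K=1$ is Theorem~\ref{thm:joint}.

\subsection{Given block lengths}
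Fix $\rho$, with block lengths $\ell_1,\ldots,\ell_c$ in any order, and let $0\leq J\leq c$.
To discount the effect of short blocks, we count together all words that differ only in their first $J$ letters.
For $x\in\{0,1\}^{c-J}$ let $\cE_x$ be the event that $\sigma\rho_{(z,x)}$ is an $n$-cycle for some $z\in\{0,1\}^J$.
Let $Z_J$ be the number of $x$ for which $\cE_x$ occurs.
Then $H=\pr[Z_J>0]$.
Write $w_J=w(\ell_1,\ldots,\ell_J)$ and $w_0=1$.

\begin{proposition}\label{prop:two}
There is an absolute constant $C$ such that
\[
\E[Z_J]=\frac{2^c}n\,w_J\qquad\text{and}\qquad\E[(Z_J)_2]\leq C\,\frac{2^c}n\sum_{j>J}\frac{2^j}{\ell_j}.
\]
Moreover, $w_0\geq w_1\geq\cdots\geq w_c\geq(1+C\sum_j2^j/\ell_j)^{-1}$, and
\begin{equation}\label{eq:upper}
H(\ell_1,\ldots,\ell_c)\leq2^{c-J}(\ell_1+\cdots+\ell_J)/n\qquad(J\geq1).
\end{equation}
\end{proposition}

In particular, $w(\ell)>0$ for every infinite list with $\sum_j2^j/\ell_j<\infty$.

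The effect of short directed cycles is captured by a random covering martingale in the sense of Kahane~\cite{Kahane}.
Let $p_1\geq p_2\geq\cdots>0$ satisfy $\sum_jp_j=1$ and $\sum_j2^{-j}/p_j<\infty$.
Independently for each $t\geq1$, let $\Pi_t$ be a Poisson process on $(\mathbb N\times\{0,1\})^t$
in which the point $((j_1,e_1),\ldots,(j_t,e_t))$ has intensity $p_{j_1}\cdots p_{j_t}/t$.
This point models a directed $t$-cycle whose $i$th arc leaves the $j_i$th longest block
and belongs to $\sigma$ or $\tau$ according to $e_i$.
A word $x\in\{0,1\}^{\mathbb N}$ \emph{uses} the point if $x_{j_i}=e_i$ for all $i$.
With $dx$ the uniform measure on words, define
\[
W_L=e^{h_L}\int\mathbf 1\{x\text{ uses no point of }\Pi_1,\ldots,\Pi_L\}\,dx.
\]
This is a non-negative martingale of mean one.
Let $W(p)$ be its limit.
Regarding words as functions on $(\mathbb N,p)$, we write $F_p(x^1,\ldots,x^r)$ for the quantity~\eqref{eq:F}.

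\begin{fact}\label{fact:W}
We have $\E[W(p)^r]=\int F_p\,dx^1\cdots dx^r\leq C_p^r(r!)^2$, where $C_p$ depends only on $p$.
\end{fact}
\begin{proof}
By inclusion--exclusion, $\E[W_L^r]$ is the integral of the exponential of the series~\eqref{eq:series} truncated at $t=L$.
As $L\to\infty$ it increases to $\int F_p$.
If two words first differ in position $j$, then $1-q_{12}\geq p_j$.
Hence $\int(1-q_{12})^{-1}dx^2\leq\sum_j2^{-j}/p_j$, and Fact~\ref{fact:F} gives the bound.
So the martingale is bounded in every $L^r$, and its moments converge.
\end{proof}

\begin{proposition}\label{prop:limit}
Consider a sequence of permutations $\rho\in\Sym_n$ with block lengths $\ell_1\leq\cdots\leq\ell_c$ such that, as $n\to\infty$,
\begin{description}
\item[B1] for each $j$ we have $\ell_j\to\ell^\infty_j<\infty$ and $\ell_{c+1-j}/n\to p_j$, where $\sum_jp_j=1$,
\item[B2] $2^c/n\to y\in(0,\infty)$,
\item[B3] $\lim_{J\to\infty}\limsup_{n\to\infty}\sum_{J<j\leq c-J}2^j/\ell_j=0$,
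\item[B4] the number of blocks of even length tends to infinity.
\end{description}
Then $w(\ell^\infty)>0$, the vector $p$ satisfies the assumptions above, and
\[
H(\ell_1,\ldots,\ell_c)\to1-\E\exp\bigl(-y\,w(\ell^\infty)W(p)\bigr).
\]
\end{proposition}

The proofs of Propositions~\ref{prop:two} and~\ref{prop:limit} are in Section~\ref{sec:moments}.

\subsection{Random block lengths}\label{sec:poisson}
Now let $\rho$ be uniform.
The block containing the point $1$ has a uniformly distributed length.
Given that length, the other blocks comprise $c_k$ blocks of each length $k$ with probability
$\prod_kk^{-c_k}/c_k!$, provided that the lengths add up to $n$.
This probability equals $e^{h_n}$ times the probability that independent $\Po(1/k)$ variables, $k\leq n$, take the values $c_k$.
We change their means to $\theta/k$ as follows.

Let $T=\theta h_n$, and let $u_1<\cdots<u_N$ be a Poisson process of rate one on $(0,T]$.
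Write $N(u)$ for the number of points in $(0,u]$.
A point $u$ represents a block of length $\lambda(u)=\min\{k:\theta h_k\geq u\}$.
Note that
\begin{equation}\label{eq:lambda}
T=\log_2n+O(1),\qquad 2^u/e\leq\lambda(u)\leq2^u,\qquad\lambda(T-v)/n\to2^{-v}\text{ for fixed }v.
\end{equation}
Put $\Sigma=\sum_j\lambda(u_j)$ and $\Delta=N+1-\log_2n$.
Let $H^+=H(\lambda(u_1),\ldots,\lambda(u_N),n-\Sigma)$ if $\Sigma<n$, and $H^+=0$ otherwise.
The likelihood ratio of the change of means is $e^{(\theta-1)h_n}\theta^{-N}$.
Therefore,
\begin{equation}\label{eq:tilt}
\pr[\cD(\sigma,\tau)\text{ is Hamiltonian}]=\frac{e^{\theta h_n}}n\,\E[\theta^{-N}H^+]
\sim\theta e^{\theta\gamma}\,n^{-\delta}\,\E[\theta^{-\Delta}H^+].
\end{equation}

We follow the process from both ends by means of the random walks
\[
R_i=i-N(i),\qquad R_i'=N-N(T-i)-i.
\]
For an integer $B\geq0$ let $\cG_B$ be the event that $R_i\geq-B$ and $R_i'\geq-B$ for all integers $0\leq i\leq T/2$.
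In Section~\ref{sec:walk} we prove the following two statements.

\begin{proposition}\label{prop:tail}
For each $\eta>0$, all sufficiently large $B$ satisfy
\[
\limsup_{n\to\infty}T^{3/2}\,\E\bigl[\theta^{-\Delta}H^+;\ \cG_B\text{ fails or }|\Delta|>B\bigr]\leq\eta.
\]
\end{proposition}

\begin{proposition}\label{prop:ends}
For each sufficiently large $B$ there are $\kappa_B>0$ and a random variable $Y_B\geq0$ with $0<\E[Y_B]\leq1$ such that
for every bounded sequence $\Delta_n\in\ZZ-\log_2n$,
\[
T^{3/2}\,\E[H^+;\ \cG_B,\ \Delta=\Delta_n]=\kappa_B\,\E[1-\exp(-2^{\Delta_n}Y_B)]+o(1).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
For large $B$ define
\[
f_B(t)=\kappa_B\sum_{D\in\ZZ-t}\theta^{-D}\,\E[1-\exp(-2^DY_B)]
=\kappa_B\,\E\bigl[Y_B^{\log_2\theta}g(t-\log_2Y_B);\ Y_B>0\bigr].
\]
The series converges uniformly, because $1<\theta<2$ and its terms are at most $\theta^{-D}\min\{1,2^D\}$.
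Thus, $f_B=g*\mu_B$ for a finite non-zero measure $\mu_B$ on $\mathbb R/\ZZ$.

Sum Proposition~\ref{prop:ends} over bounded values of $\Delta$ and use Proposition~\ref{prop:tail} for the remaining values.
This gives $T^{3/2}\E[\theta^{-\Delta}H^+;\cG_B]=f_B(\log_2n)+o(1)$.
By Proposition~\ref{prop:tail} again,
\[
\lim_{B\to\infty}\limsup_{n\to\infty}\bigl|T^{3/2}\E[\theta^{-\Delta}H^+]-f_B(\log_2n)\bigr|=0.
\]
Every point of $\mathbb R/\ZZ$ is a limit point of the sequence $\log_2n$, and the events $\cG_B$ increase with $B$.
Hence, the continuous functions $f_B$ increase with $B$ and converge uniformly to a positive function $f_\infty$.
As $\min g>0$, the measures $\mu_B$ have bounded mass, and any weak limit point $\mu_\infty$ satisfies $f_\infty=g*\mu_\infty$.
Since $T\sim\theta\ln n$, the theorem follows from~\eqref{eq:tilt} with $\mu=\theta^{-1/2}e^{\theta\gamma}\mu_\infty$.
\end{proof}

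\begin{proof}[Proof of Theorem~\ref{thm:unif}]
By K\H{o}nig's theorem every $2$-regular digraph has the form $\cD(\sigma,\sigma\rho)$.
It has no repeated arcs if and only if $\rho$ is a derangement.
In that case it arises from exactly the $2^c$ pairs $(\sigma\rho_x,\sigma\rho_{1-x})$, each of which has $c$ blocks.
Let $\cL$ be the event that there is no loop.
Then, for independent uniform $\sigma,\rho$,
\begin{equation}\label{eq:ratio}
\pr[\vec G(n,2)\text{ is Hamiltonian}]
=\frac{\E[2^{-c};\ \rho\text{ is a derangement},\ \cL,\ \cD(\sigma,\sigma\rho)\text{ is Hamiltonian}]}
{\E[2^{-c};\ \rho\text{ is a derangement},\ \cL]}.
\end{equation}
Given a derangement $\rho$, the number of loops is asymptotically $\Po(2)$ by the method of moments.
So the denominator is asymptotic to
\begin{equation}\label{eq:denom}
e^{-2}\,[z^n]\,e^{-z/2}(1-z)^{-1/2}\sim e^{-5/2}(\pi n)^{-1/2}.
\end{equation}

For the numerator, order the blocks by increasing length and fix $J\geq1$.
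Let $U$ be the union of the first $J$ blocks.
We claim that $\pr[\cL\mid\cE_x]\to1/e$, uniformly in $x$ and in derangements $\rho$ with $|U|$ bounded.
The two halves of the digraph are $\phi=\sigma\rho_{(0,x)}$ and $\phi\beta$, where $\beta$ is a derangement that preserves $U$.
By Fact~\ref{fact:return}, given $\cE_x$ and $\phi_U$, the permutation $\phi$ is uniform among those covered by $U$ with this return map.
It has no fixed point outside $U$, and $\phi(U)\cap U=\emptyset$ with probability $1-O(1/n)$.
Thus, we only need to count the points $v\notin U$ with $\phi(\beta(v))=v$.

For $k$ given points $v\notin U$, all $k$ equations hold with probability $(n-k-1)!/(n-1)!$,
unless the arcs $(\beta(v),v)$ contain a cycle, in which case the probability is zero.
The exception occurs for $O(n^{k-1})$ tuples.
So the count is asymptotically $\Po(1)$, which proves the claim.
Since $0\leq Z_J-\mathbf 1\{Z_J>0\}\leq(Z_J)_2$, Proposition~\ref{prop:two} now yields
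\begin{equation}\label{eq:numer}
n2^{-c}\,\pr[\cL,\ Z_J>0\mid\rho]=\frac{w_J}e+o(1)+O\Bigl(\sum_{j>J}\frac{2^j}{\ell_j}\Bigr).
\end{equation}
The left-hand side always lies in $[0,1]$.

To bound the error, let $C_k$ be the number of blocks of length at most $k$.
Its $j$th factorial moment is at most $h_k^j$, whence $\E[2^{C_k/2}]\leq\exp((\sqrt2-1)h_k)=O(k^{0.42})$.
The blocks with lengths in $(2^{i-1},2^i]$ contribute at most $4\cdot2^{C_{2^i}-i}$ to $\sum_j2^j/\ell_j$.
The square root of this bound has mean $O(2^{-0.08i})$.
As $\ell_J$ is large with high probability when $J$ is large,
the last term of~\eqref{eq:numer} tends to zero in probability as $J\to\infty$, uniformly in $n$.
The same estimate shows that $\sum_j2^j/\ell_j^*<\infty$ almost surely, and hence that $\kappa>0$.

Finally, $\rho$ is a derangement with probability $1/e+o(1)$.
Given this event, $(\ell_1,\ldots,\ell_J)$ converges in law to $(\ell_1^*,\ldots,\ell_J^*)$; see~\cite{ABT}.
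Thus, the numerator of~\eqref{eq:ratio} is asymptotic to $e^{-2}\kappa/n$.
Dividing by~\eqref{eq:denom} gives the formula.
We have $\kappa<1$ because $\ell_1^*=3$ with positive probability and $w(3)=3/4$.
\end{proof}

\section{Simultaneous Hamilton cycles}\label{sec:joint}

In this section we prove Proposition~\ref{prop:joint}.
Implied constants may depend on $r$.
We need two lemmas.
The first determines the total mass of $P_a$.
For $a\in\Sym_t^r$ put $\Psi(a)=(t+1)^{-r}F(a)$.

\begin{lemma}\label{lem:mass}
For all $1\leq K\leq n$ and $a\in\Sym_n^r$,
\begin{equation}\label{eq:mass}
\sum_{s\in\Sym_K^r}P_a(s)\Psi(s)=(1+O(1/K))\,\Psi(a).
\end{equation}
For $n\geq3$, the probability that every $\sigma a_k$ has at most $K$ cycles is $O((\ln n)^{rK}\Psi(a))$.
Moreover,
\begin{equation}\label{eq:left}
P_a(\alpha s_1,\ldots,\alpha s_r)=P_a(s)\qquad\text{for all }\alpha\in\Sym_K.
\end{equation}
\end{lemma}

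The second lemma provides an approximate symmetry that acts on one coordinate alone.

\begin{lemma}\label{lem:conj}
Fix $K$ and $\eps>0$, and let $a$ be $\eps$-separated.
If $s'$ arises from $s\in\Sym_K^r$ by conjugating one coordinate, then $P_a(s')=P_a(s)+o(n^{-r})$, uniformly in $a$.
\end{lemma}

\subsection{Proof of Proposition~\ref{prop:joint}}
Part (1) follows from~\eqref{eq:mass}, because $\Psi(s)\geq(K+1)^{-r}$.
On the event that defines $P_a(s)$, the permutations $\sigma a_k$ and $s_k$ have equally many cycles.
Hence $\sgn(\sigma a_k)=(-1)^{n-K}\sgn(s_k)$ for all $k$, and $s$ is admissible.

Now let $a$ be $\eps$-separated, so that $F(a)=O_\eps(1)$ by Fact~\ref{fact:F}.
Fix $L\geq\max\{K,2\}$ and consider $s\in\Sym_L^r$.
Multiply all coordinates on the left by $\alpha$, conjugate the $k$th by $\beta$,
multiply all by $\alpha^{-1}$, and conjugate the $k$th by $\beta^{-1}$.
These four operations replace $s_k$ by $\beta^{-1}\alpha^{-1}\beta\alpha s_k$ and restore the other coordinates.
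By~\eqref{eq:left} and Lemma~\ref{lem:conj}, they change $P_a$ by $o(n^{-r})$.
Commutators generate the alternating group, and~\eqref{eq:left} also lets us reverse all signs at once.
Consequently, there is a number $M_L=M_L(a)$ such that $P_a(s)=M_L+o(n^{-r})$ for all $2^{1-r}(L!)^r$ admissible $s\in\Sym_L^r$.

The average of $F(s)$ over these $s$ tends to one as $L\to\infty$.
Indeed, let $X_{jk}$ be the number of fixed points of $s_j^{-1}s_k$.
All moments of $X_{jk}$ are bounded, and Fact~\ref{fact:F} gives
\[
1\leq F(s)\leq\prod_{j<k}\frac{L+1}{L+1-X_{jk}}\leq\prod_{j<k}(1+X_{jk}).
\]
So $F(s)$ tends to one in probability and is uniformly integrable.
Thus, \eqref{eq:mass} implies
\[
M_L=\frac{2^{r-1}F(a)\,(1+o_L(1))}{((L-1)!)^r\,n^r}+o(n^{-r}),
\]
where $o_L(1)$ tends to zero as $L\to\infty$, uniformly in $a$.

Finally, let $s\in\Sym_K^r$ be admissible.
Then $P_a(s)$ is the sum of $P_a(s')$ over all $s'\in\Sym_L^r$ such that $[K]$ covers each $s_k'$ with return map $s_k$.
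By Fact~\ref{fact:return} there are $((L-1)!/(K-1)!)^r$ such tuples, and all of them are admissible.
Letting first $n\to\infty$ and then $L\to\infty$ proves part (2).\qed

\subsection{Proof of Lemma~\ref{lem:mass}}
We expose $\sigma$ one value at a time.
A \emph{system of order $t$} is an $r$-tuple $a$ of bijections $O\to I$ between two sets of size $t$.
The definition of $\Psi$ applies to systems as it stands.
To \emph{contract} a pair $(i,o)\in I\times O$, delete $i$ and $o$, and for each $k$ with $a_k(o)\neq i$
let $a_k^{-1}(i)$ be mapped to $a_k(o)$.
The contraction is \emph{closing} if $a_k(o)=i$ for some $k$.
If $\sigma:I\to O$ is a bijection with $\sigma(i)=o$, the contraction simply deletes $o$ from its cycle in each $\sigma a_k$.
It is closing exactly if one of these cycles disappears.

Start with $a^{(n)}=a$, and obtain $a^{(t-1)}$ from $a^{(t)}$ by contracting a uniformly random pair $(i_t,o_t)$.
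Then $\sigma:i_t\mapsto o_t$ is uniform and $(o_n,\ldots,o_1)$ is an independent uniform ordering.
Hence, $P_a(s)$ is the probability that none of the first $n-K$ contractions is closing
and that $a^{(K)}_k(o_j)=i_{s_k(j)}$ for all $k\leq r$ and $j\leq K$.
Given $a^{(K)}$, the orderings $(i_1,\ldots,i_K)$ and $(o_1,\ldots,o_K)$ are independent and uniform.
This proves~\eqref{eq:left}.

Let $a$ be any system of order $t\geq2$, and let $a'$ be the result of a random contraction.
We claim that
\begin{equation}\label{eq:harm}
\Psi(a')=O(\Psi(a))\qquad\text{and}\qquad\E[\Psi(a');\text{ not closing}]=(1+O(t^{-2}))\,\Psi(a).
\end{equation}
For $A\subset[r]$ with $|A|\geq2$, call $o\in O$ \emph{$A$-split} if the values $a_k(o)$, $k\in A$, are not all equal.
Call $i\in I$ \emph{$A$-split} if the values $a_k^{-1}(i)$, $k\in A$, are not all equal.
The sets $O$ and $I$ contain the same number $d_A$ of $A$-split elements.
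Let $d_A'$ be this number for $a'$.
As $1-q_A=(d_A+1)/(t+1)$, we have
\[
\frac{\Psi(a')}{\Psi(a)}=\frac{t+1}t\prod_{|A|\geq2}r_A,\qquad
r_A=\Bigl(\frac{d_A'+1}{d_A+1}\Bigr)^{(-1)^{|A|-1}}.
\]
Since $|d_A'-d_A|\leq r+1$, we have $r_A=1+O(1/(d_A+1))$.
This gives the first part of~\eqref{eq:harm}.

By inclusion--exclusion, the number of closing pairs is
\[
\sum_{A\neq\emptyset}(-1)^{|A|-1}(t-d_A)=t+\Lambda,\qquad\text{where }\Lambda=\sum_{|A|\geq2}(-1)^{|A|}d_A
\]
and $d_A=0$ for singletons.
Now consider a non-closing pair $(i,o)$.
If $i$ is not $A$-split, then its common preimage takes over the images of $o$ under all $a_k$, $k\in A$.
So $d_A'=d_A$.
By symmetry the same holds if $o$ is not $A$-split.

Suppose that both $i$ and $o$ are $A$-split.
This happens for $d_A^2-O(d_A)$ non-closing pairs.
Then $d_A'=d_A-1$, unless some $o'=a_k^{-1}(i)$, $k\in A$, ceases to be split.
Since $i$ is split, there is $j\in A$ with $a_j(o')\neq i$, and the exception requires $a_k(o)=a_j(o')$.
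For each $i$ this leaves at most $r^2$ choices of $o$, so there are $O(d_A)$ exceptional pairs.
Therefore,
\[
\E[r_A-1;\text{ not closing}]=(-1)^{|A|}d_A/t^2+O(t^{-2}).
\]
For $A\neq A'$, at most $d_Ad_{A'}$ non-closing pairs have both $r_A\neq1$ and $r_{A'}\neq1$.
Hence $\E[|r_A-1||r_{A'}-1|;\text{ not closing}]=O(t^{-2})$.
Expanding the product, we obtain
\[
\E\Bigl[\prod_Ar_A;\text{ not closing}\Bigr]=1-\frac{t+\Lambda}{t^2}+\frac\Lambda{t^2}+O(t^{-2})=1-\frac1t+O(t^{-2}).
\]
This proves~\eqref{eq:harm}.

Iterating~\eqref{eq:harm} from $t=n$ down to $t=K+1$ gives~\eqref{eq:mass}.
Finally, let $X$ be the number of closing contractions before order one is reached, and let $\zeta=1/\ln n$.
A contraction at order $t$ is closing with probability at most $r/t$.
So~\eqref{eq:harm} yields
\[
\E[\zeta^X\Psi(a^{(1)})]\leq\Psi(a)\prod_{t=2}^n\bigl(1+O(t^{-2})+O(\zeta/t)\bigr)=O(\Psi(a)).
\]
We have $\Psi(a^{(1)})\geq2^{-r}$, and $X\leq rK$ whenever every $\sigma a_k$ has at most $K$ cycles.
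The remaining assertion follows from Markov's inequality.\qed

\subsection{Proof of Lemma~\ref{lem:conj}}
Here implied constants may also depend on $K$ and $\eps$.
An \emph{interval} of a permutation is a set of consecutive points on one of its cycles.
We show first that the positions of a random point in $\sigma a_1,\ldots,\sigma a_r$ are nearly independent.

\begin{lemma}\label{lem:box}
Let $a$ be $\eps$-separated.
With probability $1-\exp(-\Omega(\sqrt n))$, every choice of intervals $L_k$ of $\sigma a_k$, $k\leq r$, satisfies
\[
\frac{|L_1\cap\cdots\cap L_r|}n=\prod_{k=1}^r\frac{|L_k|}n+O(n^{-1/4}).
\]
\end{lemma}
\begin{proof}
The \emph{type} of a map $\chi=(\chi_1,\ldots,\chi_r):[n]\to\{0,1\}^r$ is its empirical distribution.
Define $\chi^*$ by $\chi_k^*=\chi_k\circ a_k^{-1}$.
If $\chi_k$ is the indicator of an interval of $\sigma a_k$, then $\chi_k(\sigma a_k(v))=\chi_k(v)$ for all but two points $v$.
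If this holds for all $k$, then $\chi\circ\sigma$ and $\chi^*$ differ in at most $2r$ points.
Call $\chi$ \emph{stable} if it has the latter property.

Fix a type $\nu$.
For each $\chi$ of type $\nu$, the map $\chi\circ\sigma$ is uniform among the maps of type $\nu$.
Hence, the expected number of stable maps of type $\nu$ is at most $n^{O(1)}$ times the probability that
the type of $\chi^*$ is within $O(1/n)$ of $\nu$, for a uniformly random $\chi$ of type $\nu$.
At the cost of another factor $n^{O(1)}$, we may instead draw the values $\chi(v)$ independently from $\nu$.
Let $\nu^*$ be the resulting expected type of $\chi^*$.
Each value of $\chi$ influences at most $r$ values of $\chi^*$.
By the bounded differences inequality, the type of $\chi^*$ is within $n^{-1/4}$ of $\nu^*$
with probability $1-\exp(-\Omega(\sqrt n))$.
There are $n^{O(1)}$ types.
So with probability $1-\exp(-\Omega(\sqrt n))$, the type of every stable map satisfies
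$\|\nu-\nu^*\|_\infty\leq2n^{-1/4}$.

Consider such a type.
Let $\omega$ have law $\nu$, and put $\kappa_A=\E\prod_{k\in A}(\omega_k-\E\omega_k)$ for $A\neq\emptyset$.
Then $|\kappa_A|\leq1$, and $\kappa_A=0$ if $|A|=1$.
For $v\in[n]$ partition $A$ according to the value of $a_k^{-1}(v)$.
The expectation of the same product under $\nu^*$ is the average over $v$ of the product of $\kappa_C$ over the parts $C$.
If $|A|\geq2$, there is more than one part for $d_A\geq\eps n$ points $v$.
Therefore,
\[
\eps|\kappa_A|\leq O(n^{-1/4})+\max_{\emptyset\neq C\subsetneq A}|\kappa_C|.
\]
By induction $\kappa_A=O(n^{-1/4})$ for all $A$, and thus $\E\prod_k\omega_k=\prod_k\E\omega_k+O(n^{-1/4})$.
\end{proof}

Given $\sigma$, let $\pi_k(s_k)$ be the probability that $\{o_1,\ldots,o_K\}$ covers $\sigma a_k$ with return map $s_k$.
As the points $o_j$ are exchangeable, $\pi_k$ is invariant under conjugation.
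It therefore suffices to prove that
\begin{equation}\label{eq:prod}
P_a(s)=\E\prod_{k=1}^r\pi_k(s_k)+o(n^{-r}).
\end{equation}
Permutations $\sigma$ for which some $\sigma a_k$ has more than $K$ cycles contribute to neither side.
Those that violate Lemma~\ref{lem:box} contribute $o(n^{-r})$.

Fix any other $\sigma$, and let $Q=n^{1/(8r)}$.
Cut the cycles of each $\sigma a_k$ into $O(Q)$ intervals of size at most $n/Q$.
A uniformly random point lies in one interval for each $k$.
By Lemma~\ref{lem:box}, the joint law of these $r$ intervals is within $O(Q^rn^{-1/4})=O(n^{-1/8})$ of
the product of its marginals in total variation.
With probability $1-O(1/Q)$, the $K$ marked points lie in distinct intervals for every $k$.
In that case the intervals determine whether the points cover $\sigma a_k$, and they determine the return map.
Hence, given $\sigma$, the event that defines $P_a(s)$ has probability $\prod_k\pi_k(s_k)+O(1/Q)$.
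By Lemma~\ref{lem:mass}, the total error is $O(Q^{-1}(\ln n)^{rK}n^{-r})=o(n^{-r})$.
This proves~\eqref{eq:prod}.\qed

\section{The moment computation}\label{sec:moments}

For words $x,x'\in\{0,1\}^c$ let $d(x,x')$ be the number of points at which $\rho_x$ and $\rho_{x'}$ differ.
Proposition~\ref{prop:joint}(1) with $K=1$ and Fact~\ref{fact:F} show that
\begin{equation}\label{eq:rfold}
\pr[\sigma\rho_{x^1},\ldots,\sigma\rho_{x^r}\text{ are all $n$-cycles}]
=O_r\Bigl(\frac1n\prod_{k=2}^r\sum_{i<k}\frac1{d(x^i,x^k)+1}\Bigr).
\end{equation}
Given $x$, there are $2^{j-1}$ words $x'$ whose last difference from $x$ is in position $j$.
Each of them satisfies
\begin{equation}\label{eq:dist}
d(x,x')+1\geq\ell_j.
\end{equation}

For $J\geq1$ let $U$ be the union of the first $J$ blocks, and let $m=|U|$.
Let $\cC$ be the set of permutations $\eta$ of $U$ such that $\eta\rho_z$ is an $m$-cycle for some $z\in\{0,1\}^J$.
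Then $|\cC|=m!\,H(\ell_1,\ldots,\ell_J)$, that is,
\begin{equation}\label{eq:C}
|\cC|/(m-1)!=2^Jw_J.
\end{equation}
By Fact~\ref{fact:return}, the event $\cE_x$ occurs if and only if $U$ covers $\sigma\rho_{(0,x)}$ and the return map lies in $\cC$.

\subsection{Proof of Proposition~\ref{prop:two}}
As $\sigma\rho_{(0,x)}$ is uniform, Fact~\ref{fact:return} and~\eqref{eq:C} give $\pr[\cE_x]=2^Jw_J/n$.
This also holds for $J=0$, and it yields the first moment.
For the second, sum~\eqref{eq:rfold} with $r=2$ over all pairs of words that differ in some position $j>J$, and use~\eqref{eq:dist}.

By definition, $H=2^cw_c/n$.
Markov's inequality $H\leq\E[Z_J]$ therefore gives $w_c\leq w_J$.
Applied to initial segments of the list, this shows that $w_J$ is non-increasing.
It also gives~\eqref{eq:upper}, because $w_J\leq2^{-J}m$.
The lower bound on $w_c$ follows from $H\geq\E[Z_0]^2/\E[Z_0^2]$.\qed

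\subsection{Proof of Proposition~\ref{prop:limit}}
By {\bf B1}--{\bf B3} and Fatou's lemma, $\sum_j2^j/\ell_j^\infty$ converges, all $p_j$ are positive,
and $\sum_j2^{-j}/p_j$ converges.
In particular $w(\ell^\infty)>0$.
Moreover, $\sum_{j\leq c}2^j/\ell_j$ remains bounded as $n\to\infty$.

Fix $r$ and $J\geq1$.
For large $n$ the lengths $\ell_1,\ldots,\ell_J$ are constant, and hence so are $m$ and $w_J$.
We have
\[
\E[(Z_J)_r]=\sum\pr[\cE_{x^1}\cap\cdots\cap\cE_{x^r}],
\]
summed over tuples of distinct words in $\{0,1\}^{c-J}$.
Call a tuple \emph{spread} if any two of its words differ on one of the $J$ longest blocks.

\smallskip\noindent\emph{Tuples that are not spread.}
After reordering, the last difference between $x^1$ and $x^2$ is in a position $j$ with $J<j\leq c-J$.
Extend the words to $\{0,1\}^c$ in all possible ways and apply~\eqref{eq:rfold}.
By~\eqref{eq:dist}, summing over $x^r,\ldots,x^3$ in turn produces bounded factors.
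The sum over $x^2$ gives $O(\sum_{J<j\leq c-J}2^j/\ell_j)$, and the sum over $x^1$ gives $2^c/n$.
So these tuples contribute
\begin{equation}\label{eq:near}
O_r\Bigl(\sum_{J<j\leq c-J}2^j/\ell_j\Bigr),
\end{equation}
with a constant that does not depend on $J$.

\smallskip\noindent\emph{Spread tuples.}
Let $a_k$ be the restriction of $\rho_{(0,x^k)}$ to $[n]\setminus U$.
The tuple $a$ is $(p_J/2)$-separated for large $n$.
Let $\sigma'$ be the return map of $\sigma$ on $[n]\setminus U$.
By Fact~\ref{fact:return}, the return map of $\phi_k=\sigma\rho_{(0,x^k)}$ on $[n]\setminus U$ is $\sigma'a_k$.
Furthermore, $U$ covers $\phi_k$ if and only if $\sigma(U)\setminus U$ covers $\sigma'a_k$.

The permutation $\sigma'$ is uniform.
It is independent of the set $\sigma(U)\setminus U$, which is uniform given its size.
The event $\sigma(U)\cap U\neq\emptyset$ has probability $O(1/n)$,
so by Proposition~\ref{prop:joint}(1) it contributes $O(n^{-r-1})$ to $\pr[\bigcap_k\cE_{x^k}]$.
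On the complementary event, $(\sigma(u))_{u\in U}$ is a uniformly random tuple of distinct points, independent of $\sigma'$.
The bijection $u\mapsto\sigma(u)$ then identifies the return map of $\phi_k$ on $U$ with that of $\sigma'a_k$ on $\sigma(U)$.
Hence, by Proposition~\ref{prop:joint}(2) with $K=m$,
\[
\pr\Bigl[\bigcap_k\cE_{x^k}\Bigr]=\sum_{s\in\cC^r}P_a(s)+o(n^{-r})
=\frac{2^{r-1}F(a)\,|\{s\in\cC^r:s\text{ is admissible}\}|+o(1)}{((m-1)!)^r\,n^r}.
\]

By {\bf B4} there is a block of even length $o(n)$ that is not among the $J$ shortest or the $J$ longest.
Changing the letters of $x^1,\ldots,x^r$ on this block keeps the tuple spread and alters $F(a)$ by $o(1)$.
These changes realise each vector of signs $(\sgn a_k)_{k\leq r}$ once.
Thus, each $s$ is admissible for a fraction $2^{1-r}$ of them.
By {\bf B1}, the vector of normalised block lengths, in decreasing order, converges to $p$ in the $1$-norm.
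Together with~\eqref{eq:C} and {\bf B2}, this shows that the contribution of the spread tuples tends to
\begin{equation}\label{eq:far}
(yw_J)^r\int F_p(x^1,\ldots,x^r)\,\mathbf 1\{\text{any two words differ in their first $J$ letters}\}\,dx^1\cdots dx^r.
\end{equation}

As $J\to\infty$, the expression~\eqref{eq:far} tends to $(yw(\ell^\infty))^r\,\E[W(p)^r]$ by Fact~\ref{fact:W},
while~\eqref{eq:near} becomes negligible by {\bf B3}.
Hence, if $J=J(n)\to\infty$ slowly enough, all factorial moments of $Z_J$ converge to those of
the mixed Poisson variable $\Po(yw(\ell^\infty)W(p))$.
By Fact~\ref{fact:W}, the $r$th moment of this variable is at most $C^r(r!)^2$ for some constant $C$.
Carleman's criterion for distributions on $[0,\infty)$ shows that the moments determine its law.
So $Z_J$ converges to it in distribution, and the assertion follows because $H=\pr[Z_J>0]$.\qed

\section{Averaging over the block lengths}\label{sec:walk}

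We keep the notation of Section~\ref{sec:poisson}.
Let $T'=\lceil T\rceil$, and let $b_i$ be the number of points in $(i-1,i]$.
Thus, $R_i=i-b_1-\cdots-b_i$ for $0\leq i\leq T'$, and $R_{T'}=-\Delta+O(1)$.
Put $M=-\min_{0\leq i\leq T'}R_i\geq0$.

Our process is a Poisson process on $(0,T']$ conditioned to have no point beyond $T$,
an event of probability at least $1/e$.
In upper bounds we may therefore treat the $b_i$ as independent $\Po(1)$ variables.
We will use the identity
\begin{equation}\label{eq:shift}
\E[b_i\,\psi(b_1,\ldots,b_{T'})]=\E[\psi(b_1,\ldots,b_i+1,\ldots,b_{T'})]
\end{equation}
for such variables.

Since $R_i'\geq N-T'+R_{T'-i}$ and $N(u)$ is monotone, there is an absolute constant $C_0$ such that
\begin{equation}\label{eq:compare}
\cG_B\text{ holds if }M+|\Delta|+C_0\leq B,\qquad\text{and}\qquad M\leq B+|\Delta|+C_0\text{ on }\cG_B.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:tail}}
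Suppose that $M=a$ and $R_{T'}=-k$.
Then $k\leq a$, and $R_s=-a$ for some $s$.
The $s+a$ points in $(0,s]$ represent blocks of total length at most $\sum_{i\leq s}b_i2^i$.
Apply~\eqref{eq:upper} to these blocks, or use $H^+\leq2^\Delta$ if $s=0$.
In either case,
\[
H^+\leq2^{\Delta-a}\Bigl(1+\sum_{i\leq s}b_i2^{i-s}\Bigr).
\]
By~\eqref{eq:shift}, for $i\leq s$ we have
\[
\E[b_i;\ R_j\geq-a\text{ for all }j\leq s,\ R_s=-a]\leq Q_s(a,1).
\]
We sum over $s$ and use the Markov property and Theorem~\ref{thm:walk}(1):
\begin{align*}
\E[H^+;\ M=a,\ R_{T'}=-k]&=O(2^{k-a})\sum_{s=0}^{T'}\bigl(Q_s(a,0)+Q_s(a,1)\bigr)Q_{T'-s}(0,a-k)\\
&=O\bigl(2^{k-a}(a+1)(a-k+1)\,T^{-3/2}\bigr).
\end{align*}
Here $\theta^{-\Delta}=O(\theta^{-k})$, and $\theta^{-k}2^{k-a}=\theta^{-a}(\theta/2)^{a-k}$.
As $1<\theta<2$, the resulting bounds are summable over $a\geq0$ and $k\leq a$.
So the terms with $a+|k|$ large contribute an arbitrarily small multiple of $T^{-3/2}$.
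The assertion follows from~\eqref{eq:compare}.\qed

\subsection{Proof of Proposition~\ref{prop:ends}}
Fix $B$.
By passing to a subsequence we may assume that $2^{\Delta_n}\to y\in(0,\infty)$.
Let $\cG$ be the event that $\cG_B$ holds and $\Delta=\Delta_n$.

\smallskip\noindent\emph{The two ends.}
Let $m=\lfloor T/2\rfloor$.
The walks $(R_i)_{i\leq m}$ and $(R_i')_{i\leq m}$ and the number $X$ of points in $(m,T-m]$ are independent,
and $X$ is Poisson with mean less than two.
Write $Q,V$ and $Q',V'$ for the quantities that Theorem~\ref{thm:walk} associates with the two walks.
We have $N=2m-R_m+R_m'+X$.
So the condition $\Delta=\Delta_n$ prescribes a bounded value for $R_m'-R_m+X$.

For each fixed integer $j$, Theorem~\ref{thm:walk} gives
\[
\sum_zQ_m(B,z)Q_m'(B,z+j)=\bigl(V(B)V'(B)+o(1)\bigr)\,m^{-3/2}\int_0^\infty\varphi(u)^2\,du.
\]
The sum is also $O(m^{-3/2})$ uniformly in $j$.
Averaging over $X$, we obtain
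\begin{equation}\label{eq:PG}
\pr[\cG]\sim\kappa_BT^{-3/2},
\end{equation}
where $\kappa_B>0$ depends only on $B$.

The same calculation applies if we first prescribe the points within a fixed integer distance $L$ of both ends.
It shows that, given $\cG$, the density of these points relative to the unconditioned process converges to
\begin{equation}\label{eq:dens}
\frac{V(B+R_L)}{V(B)}\mathbf 1\Bigl\{\min_{i\leq L}R_i\geq-B\Bigr\}\cdot
\frac{V'(B+R_L')}{V'(B)}\mathbf 1\Bigl\{\min_{i\leq L}R_i'\geq-B\Bigr\}.
\end{equation}
By the harmonicity of $V$ and $V'$, these are consistent probability densities.
They define two independent point processes $u_1<u_2<\cdots$ and $v_1<v_2<\cdots$ on $(0,\infty)$,
where the $v_j$ are distances from $T$.
Their laws depend only on $B$.
By Scheff\'e's lemma the two ends of the conditioned process converge to them.

Both limit processes have infinitely many points.
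For $(v_j)$ this is forced by $R_i'\geq-B$.
For $(u_j)$ it holds because the first factor of~\eqref{eq:dens} is $O(L)$,
whereas $\pr[N(L)\leq j]$ is exponentially small in $L$.

\smallskip\noindent\emph{The middle.}
On $\cG$ we have $M\leq B'$ for a constant $B'$, by~\eqref{eq:compare}, and $R_{T'}$ has a prescribed bounded value.
Hence, Theorem~\ref{thm:walk}(1) and~\eqref{eq:shift} yield
\[
\E[2^{-R_i};\cG]=O\bigl((i+1)^{-3/2}(T'-i+1)^{-3/2}\bigr),\qquad\E[b_i;\cG]=O(T^{-3/2}).
\]
Let $\eps_{n,L}=\sum_{L\leq i\leq T'-L}(2^{-R_i}+b_i2^i/n)$.
Together with~\eqref{eq:PG}, these bounds give
\begin{equation}\label{eq:middle}
\E[\eps_{n,L}\mid\cG]=O(L^{-1/2}).
\end{equation}

Further, on $\cG$ at least $m-B$ points lie in $(T-m,T]$.
Given their numbers in the unit intervals $(T-i,T-i+1]$, the points are independent and uniform in these intervals.
For large $n$ each of them represents an even length with probability at least $1/3$.
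So the number of even lengths tends to infinity in probability.

\smallskip\noindent\emph{Passing to the limit.}
Condition on $\cG$, pass to a further subsequence and apply Skorokhod's representation theorem.
We may then assume that, almost surely, both ends converge, the number of even lengths tends to infinity,
and $\lim_L\lim_n\eps_{n,L}=0$.
By~\eqref{eq:lambda} and the second summand of $\eps_{n,L}$, the ratio $\Sigma/n$ converges to $\Sigma_\infty=\sum_j2^{-v_j}$.
Given the numbers of points $v_j$ in the unit intervals, their positions are independent and uniform.
Thus, $\pr[\Sigma_\infty=1]=0$.

If $\S_\infty:=\Sigma_\infty>1$, then $H^+=0$ for large $n$.
If $\Sigma_\infty<1$, let $\ell_j^\infty=\lambda(u_j)$, and let $p$ be the decreasing rearrangement of
$1-\Sigma_\infty,2^{-v_1},2^{-v_2},\ldots$.
Then {\bf B1}, {\bf B2} and {\bf B4} hold.
By~\eqref{eq:lambda}, the points in $(i-1,i]$ contribute $O(2^{-R_i})$ to $\sum_j2^j/\ell_j$.
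So the first summand of $\eps_{n,L}$ gives {\bf B3}.

Define $Y_B=w(\ell^\infty)W(p)$ if $\Sigma_\infty<1$, and $Y_B=0$ otherwise.
Proposition~\ref{prop:limit} and bounded convergence show that
\[
\E[H^+\mid\cG]\to\E[1-\exp(-yY_B)].
\]
The law of $Y_B$ depends only on $B$, so together with~\eqref{eq:PG} this proves the asserted formula.

Finally, $0<w(\ell^\infty)\leq1$ and $\E[W(p)\mid p]=1$ on the event $\Sigma_\infty<1$.
It remains to check that this event has positive probability for large $B$.
By~\eqref{eq:dens}, we have $v_1>B$ with positive probability.
Given this, the expected number of points in each later unit interval is bounded by an absolute constant,
because $V'(x)=\Theta(x+1)$.
Hence $\E[\Sigma_\infty\mid v_1>B]=O(2^{-B})$, which is less than one for large $B$.\qed

\end{document}
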